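\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\title{The fundamental group of a smooth $n$-fold in $\PP^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth projective variety of dimension $n\geq 2$ in $\PP^{2n-1}$ is simply connected, while in $\PP^{2n+1}$ its fundamental group can be that of any smooth projective variety. We show that $\PP^{2n}$ does not have the second property. For every $n$ there is a cocompact lattice in $\mathrm{PU}(2,1)$ which is not the fundamental group of any smooth $n$-fold in $\PP^{2n}$.
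\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset \PP^M$ be a smooth connected projective variety over $\CC$ of dimension $n\geq 2$. When the codimension is small, the topology of $X$ resembles that of the ambient space. In particular, Barth and Larsen \cite{BL} proved that $X$ is simply connected if $M\leq 2n-1$. When $M\geq 2n+1$ the embedding says nothing about $\pi_1(X)$. Call a group \emph{projective} if it is the fundamental group of some smooth projective variety. Taking products with projective spaces and applying the Lefschetz theorem, we may realize any projective group in dimension $n$, and a general projection then gives an embedding in $\PP^{2n+1}$.

This leaves the single value $M=2n$, and the question of whether every projective group occurs there too. Nontrivial groups do appear. There are scrolls over elliptic curves in each $\PP^{2n}$, and Horrocks and Mumford \cite{HM} constructed abelian surfaces in $\PP^4$. On the other hand, the degree $d$ and the normal bundle $N$ of a smooth $n$-fold in $\PP^{2n}$ satisfy the self-intersection formula $c_n(N)=d^2$. Ellingsrud and Peskine \cite{EP} used this formula to show that the smooth surfaces in $\PP^4$ which are not of general type form finitely many families. Their theorem does not exclude any group, because every projective group is carried by infinitely many families of surfaces of general type. We know of no earlier example of a projective group which fails to occur, even for $n=2$.

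A related question about hypersurfaces was answered recently by Chen, Lazarsfeld, and Moretti \cite{CLM}. They found curves which are not dominated by any smooth plane curve, and concluded that some surfaces are not birational to a normal surface in $\PP^3$. Ottem observed that a complete intersection of ten quadrics in $\PP^{11}$ is such a curve \cite[Remark 2.2]{CLM}. These arguments extend a map of low degree from a plane curve to the whole plane, in the tradition of Serrano \cite{Serrano} and Paoletti \cite{Paoletti}. They rely on the special geometry of a divisor in $\PP^2$. For a subvariety of $\PP^{2n}$ of codimension $n$ we have no comparable control over the defining equations.

We show that the self-intersection formula alone forces maps of low degree to extend to first order, and that this is enough to restrict the fundamental group. Recall that $\Gamma$ is a \emph{retract} of a group $G$ if the identity map of $\Gamma$ factors through $G$.

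\begin{theorem}\label{main}
For every $n\geq 2$ there is a smooth projective surface $Y$, uniformized by the complex ball, with the following property. If $X\subset\PP^{2n}$ is a smooth projective variety of dimension $n$, then $\pi_1(Y)$ is not a retract of $\pi_1(X)$. In particular, the projective group $\pi_1(Y)$ is not the fundamental group of any smooth $n$-fold in $\PP^{2n}$.
\end{theorem}

The theorem also excludes $\pi_1(Y)\times G$ for every projective group $G$. The surface $Y$ is an explicit finite \'etale cover of a surface of Hirzebruch \cite{Hirzebruch}, and any further finite \'etale cover has the same property. We do not determine exactly which groups occur, and the method gives no information about finite groups.

Section \ref{slopes} collects the facts we need on slopes of vector bundles. In section \ref{ball} we construct ball quotients whose fundamental group forces a morphism to a complete intersection of many quadrics. Section \ref{mainsection} shows that a smooth $n$-fold in $\PP^{2n}$ has no such morphism, which proves Theorem \ref{main}. The last section gives a quantitative form of the theorem: for suitable groups, a general projection to $\PP^{2n}$ always has nearly the largest possible number of double points.

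\section{Slopes of vector bundles}\label{slopes}

All varieties are irreducible and defined over $\CC$, and all curves are smooth and projective. Our reference for semistable sheaves is \cite{HL}.

\begin{definition}
Let $E$ be a vector bundle of rank $m$ on a curve. The \emph{slopes} of $E$ are the numbers
\[
\mu_1(E)\geq \mu_2(E)\geq \dots\geq \mu_m(E)=\mu_{\min}(E)
\]
obtained by listing the slope of each graded piece of the Harder--Narasimhan filtration as many times as its rank. We write $E^{\geq t}$ and $E^{>t}$ for the steps of the filtration made of the pieces of slope at least $t$, and greater than $t$, respectively.
\end{definition}

We will use the following standard properties.
\begin{enumerate}
\item[(S1)] Every quotient sheaf $Q$ of $E$ satisfies $\deg Q\geq \rk(Q)\,\mu_{\min}(E)$. In particular there is no nonzero map from $E$ to a line bundle of degree less than $\mu_{\min}(E)$.
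\item[(S2)] If $E$ is an extension of $E''$ by $E'$, then $\mu_{\min}(E)\geq\min(\mu_{\min}(E'),\mu_{\min}(E''))$.
\item[(S3)] If $G\subset E$ has rank at least $i$, then $\mu_i(E)\geq\mu_{\min}(G)$. This holds because $E^{>\mu_i(E)}$ has rank less than $i$, so that $G$ maps nontrivially to $E/E^{>\mu_i(E)}$.
\item[(S4)] Tensor products and symmetric powers of semistable bundles are semistable.
\end{enumerate}

Extending a bundle by a line bundle of nonnegative degree cannot lower its slopes by much.

\begin{lemma}\label{half}
Let $0\to T\to \widetilde E\to E\to 0$ be an exact sequence of vector bundles on a curve, where $T$ is a line bundle with $\deg T\geq 0$ and $\mu_{\min}(E)>0$. Then $\mu_i(\widetilde E)\geq \frac12\mu_i(E)$ for $1\leq i\leq\rk E$.
\end{lemma}

\begin{proof}
Put $\mu=\mu_i(E)$ and $G=E^{\geq\mu}$, and let $\widetilde G\subset\widetilde E$ be the preimage of $G$. Let $q$ be the rank of $Q=\widetilde G/\widetilde G^{\geq\mu/2}$, and suppose that $q\geq2$. All slopes of $Q$ are less than $\mu/2$, so $\deg Q<q\mu/2$. The image of $T$ in $Q$ has nonnegative degree, and the cokernel is a quotient of $G$ of rank at least $q-1$. By (S1) we get $\deg Q\geq (q-1)\mu\geq q\mu/2$, a contradiction. Thus $q\leq 1$, the bundle $\widetilde G^{\geq\mu/2}$ has rank at least $\rk G\geq i$, and (S3) applies.
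\end{proof}

The next lemma bounds the slopes of a normal bundle from above. The proof is the usual count of jets along a subvariety with ample normal bundle, as in \cite{Hartshorne,Bost}, carried out with each slope kept separate.

\begin{lemma}\label{volume}
Let $Z$ be a smooth projective variety of dimension $m+1$, let $L$ be an ample divisor on $Z$, and let $C\subset Z$ be a curve whose normal bundle $N$ has $\mu_{\min}(N)>0$. Then
\[
L^{m+1}\prod_{i=1}^m\mu_i(N)\leq (L\cdot C)^{m+1}.
\]
\end{lemma}

\begin{proof}
Write $\ell=L\cdot C$ and $\mu_i=\mu_i(N)$. Filtering sections by their order of vanishing along $C$ gives
\[
h^0(Z,kL)\leq\sum_{j\geq0}h^0\bigl(C,\Sym^jN^\vee\otimes\OO_C(kL)\bigr).
\]
The Harder--Narasimhan filtration of $N$ induces a filtration of each $\Sym^jN^\vee$, whose graded pieces are tensor products of symmetric powers of semistable bundles. These pieces are semistable by (S4). As $j$ varies, their slopes, repeated according to rank, are the numbers $-\sum a_i\mu_i$ with $a\in\mathbb{Z}_{\geq0}^m$.

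A semistable bundle of rank $\rho$ and slope $s$ has no sections if $s<0$. If $s\geq0$ it has at most $\rho(s+1)$ independent sections, as one sees by twisting down by a divisor of degree $\lfloor s\rfloor+1$. Therefore
\[
h^0(Z,kL)\leq\sum_{\sum a_i\mu_i\leq k\ell}\Bigl(k\ell-\sum a_i\mu_i+1\Bigr).
\]
We divide by $k^{m+1}$ and let $k\to\infty$. The left side tends to $L^{m+1}/(m+1)!$, and the right side tends to
\[
\int_{\mathbb{R}_{\geq0}^m}\max\Bigl(\ell-\sum a_i\mu_i,\,0\Bigr)\,da=\frac{\ell^{m+1}}{(m+1)!\,\prod\mu_i}.\qedhere
\]
\end{proof}

\begin{example}\label{ci}
Let $C\subset\PP^{m+1}$ be a curve of degree $d$. By the Euler sequence its normal bundle $N_C$ is a quotient of $\OO_C(1)^{\oplus(m+2)}$, so $\mu_{\min}(N_C)\geq d$. Lemma \ref{volume} says that the ratio
\[
B(C)=\frac{d^{m+1}}{\prod_{i=1}^m\mu_i(N_C)}
\]
is at least $1$. For a complete intersection of type $(e_1,\dots,e_m)$ the slopes are the numbers $e_id$, and $B(C)=1$. We regard $B(C)$ as a measure of the distance from $C$ to a complete intersection.
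\end{example}

Finally we recall how semistability behaves under restriction to curves. On an $n$-fold with a very ample divisor $H$, the degree of a sheaf is $c_1\cdot H^{n-1}$. The following is the general form of the Grauert--M\"ulich theorem.

\begin{theorem}[{\cite[Theorem 3.1.2]{HL}}]\label{GM}
Let $X$ be a smooth projective variety of dimension $n\geq2$, let $H$ be very ample, and let $G$ be a slope semistable torsion free sheaf. If $C$ is the intersection of $n-1$ general members of $|H|$, then $\mu_i(G|_C)-\mu_{i+1}(G|_C)\leq H^n$ for all $i<\rk G$.
\end{theorem}

\section{Ball Quotients}\label{ball}

By a \emph{ball quotient} we mean a smooth projective surface $Y$ whose universal cover is the unit ball in $\CC^2$. Its fundamental group is a torsion free cocompact lattice in $\mathrm{PU}(2,1)$. Ball quotients let us pass from homomorphisms of groups to morphisms of varieties, by the following theorem of Siu and Carlson--Toledo.

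\begin{theorem}[{\cite{Siu}, \cite[\S7]{CT}}]\label{rigidity}
Let $f\colon X\to Y$ be a harmonic map from a compact K\"ahler manifold to a ball quotient. If $df$ has real rank greater than $2$ at some point, then $f$ is holomorphic or antiholomorphic. Otherwise, either the image of $f$ is a point or a closed geodesic, or $f$ factors through a holomorphic map to a compact Riemann surface.
\end{theorem}

We write $\overline X$ for the complex conjugate of a variety $X$.

\begin{lemma}\label{retract}
Let $X$ be a smooth projective variety and $Y$ a ball quotient. If $\pi_1(Y)$ is a retract of $\pi_1(X)$, then $X$ or $\overline X$ has a surjective morphism to $Y$.
\end{lemma}

\begin{proof}
Since $Y$ is aspherical, the retraction is induced by a continuous map $f\colon X\to Y$. Since $Y$ is compact and negatively curved, we may take $f$ to be harmonic \cite{ES}. Suppose $df$ has rank at most $2$ everywhere. By Theorem \ref{rigidity} the identity of $\pi_1(Y)$ then factors through the fundamental group of a graph or of a compact Riemann surface. Such a group has no rational cohomology in degree $4$, whereas $H^4(\pi_1(Y),\mathbb{Q})=H^4(Y,\mathbb{Q})\neq0$. Hence $df$ has rank greater than $2$ somewhere. So $f$ is holomorphic or antiholomorphic of generic real rank $4$, and it is surjective.
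\end{proof}

The obstruction in the next section concerns maps to the following curves.

\begin{definition}
A \emph{Humbert curve of type $r$} is a curve with function field
\[
\CC(x,y_1,\dots,y_r),\qquad y_j^2=x-a_j,
\]
where $a_1,\dots,a_r$ are distinct complex numbers.
\end{definition}

Eliminating $x$ exhibits such a curve as an intersection of $r-1$ quadrics in $\PP^r$. We reach Humbert curves of arbitrarily large type from one fixed curve by pulling back along multiplication on an elliptic curve. This device is due to Bogomolov and Tschinkel \cite{BT}.

\begin{lemma}\label{cover}
Let $D$ be a curve of genus $2$. For every $r$, some finite \'etale cover of $D$ dominates a Humbert curve of type $r$.
\end{lemma}

\begin{proof}
Call a divisor even if all its coefficients are even. Adjoining the square root of a function with even divisor gives an \'etale cover.

Write $D$ as $v^2=\prod_{i=1}^6(t-b_i)$, and put $q=\prod_{i=1}^4(t-b_i)$. The divisor of $q$ on $D$ is even, so adjoining $s=\sqrt q$ gives an \'etale double cover $D'\to D$. Let $A$ be the genus one curve $s^2=q(t)$. The induced map $g\colon D'\to A$ is obtained by adjoining a square root of $(t-b_5)(t-b_6)$. This function has a simple zero at each point of $A$ over $b_5$. We take one such point $o$ as the origin of $A$, so that $g^*(o)$ is even.

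Choose $k$ with $k^2-1\geq 2r$, and let $D''$ be a connected component of
\[
\{(p,e)\in D'\times A \mid g(p)=ke\}.
\]
The first projection $D''\to D'$ is \'etale. Let $h\colon D''\to A$ be the second projection. The pullback of $g^*(o)$ to $D''$ is the sum of the divisors $h^*(e)$ over the $k$-torsion points $e$. These divisors have disjoint supports, so each of them is even.

Let $x$ be a function on $A$ with polar divisor $2(o)$. For a nonzero $k$-torsion point $e$, the function $x-x(e)$ has divisor $(e)+(-e)-2(o)$, and this becomes even on $D''$. There are at least $(k^2-1)/2\geq r$ distinct values $x(e)$. Let $a_1,\dots,a_r$ be $r$ of them. Adjoining the square roots of $x-a_1,\dots,x-a_r$ to $\CC(D'')$ gives the required cover.
\end{proof}

\begin{example}\label{hirz}
Let $\ell_1,\dots,\ell_6$ be equations of the six lines joining four general points of $\PP^2$. Let $Y_0$ be the minimal resolution of the normal cover of $\PP^2$ obtained by adjoining fifth roots of all the ratios $\ell_i/\ell_1$. Hirzebruch \cite{Hirzebruch} proved that $Y_0$ is a ball quotient.

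Three of the lines are concurrent, so we may assume that $\ell_1=\ell_2+\ell_3$. Then $Y_0$ carries nonconstant rational functions $\alpha,\beta$ with $\alpha^5+\beta^5=1$. The functions $t=\alpha\beta$ and $v=\alpha^5-\beta^5$ satisfy $v^2=1-4t^5$, and define a dominant rational map from $Y_0$ to a curve $D$ of genus $2$. This map is a morphism because $Y_0$ is smooth and $D$ is not rational.
\end{example}

\begin{proposition}\label{groups}
For every $r$ there is a finite \'etale cover $Y_r$ of $Y_0$ with the following property. If $X$ is a smooth projective variety and a subgroup of finite index in $\pi_1(Y_r)$ is a retract of $\pi_1(X)$, then $X$ or $\overline X$ has a nonconstant morphism to a Humbert curve of type $r$.
\end{proposition}

\begin{proof}
Let $\widetilde D\to D$ be the cover given by Lemma \ref{cover}, and let $Y_r$ be a connected component of $Y_0\times_D\widetilde D$. It is \'etale over $Y_0$ and maps onto $\widetilde D$, hence onto a Humbert curve of type $r$. The same is true of every finite \'etale cover of $Y_r$. Now apply Lemma \ref{retract}.
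\end{proof}

\section{Main Result}\label{mainsection}

We now show that a smooth $n$-fold in $\PP^{2n}$ cannot dominate a Humbert curve of large type. The argument has two parts. First, the self-intersection formula produces a curve $C\subset X$ for which $B(C)$ is bounded in terms of $n$. Second, a curve with bounded $B(C)$ dominates only Humbert curves of bounded type.

The first part rests on a comparison between the top Chern class of a bundle and the product of its slopes.

\begin{proposition}\label{chern}
Let $X$ be a smooth projective variety of dimension $n\geq2$, let $H$ be very ample, and put $d=H^n$. Let $N$ be a vector bundle of rank $n$ such that $N(-H)$ is globally generated. If $C$ is the intersection of $n-1$ general members of $|H|$, then
\[
c_n(N)\leq (2n^3)^n\,d^{1-n}\prod_{i=1}^n\mu_i(N|_C).
\]
\end{proposition}

\begin{proof}
Let $0=N_0\subset N_1\subset\dots\subset N_l=N$ be the Harder--Narasimhan filtration on $X$ for slope semistability with respect to $H$. Let $G_j=N_j/N_{j-1}$ have rank $\rho_j$ and slope $\sigma_j$. Since $N(-H)$ is globally generated, $\sigma_1>\dots>\sigma_l\geq d$. The torsion free quotient $Q_j=N/N_{j-1}$ therefore has degree at most $n\sigma_j$.

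Choose a birational morphism $p\colon X'\to X$ from a smooth projective variety such that each $Q_j'=p^*Q_j/(\text{torsion})$ is locally free. We also write $H$ for $p^*H$. There are surjections of globally generated bundles
\[
p^*N=Q'_1\to Q'_2\to\dots\to Q'_l\to Q'_{l+1}=0.
\]
The classes $A_j=c_1(Q'_j)$ are nef, and $A_j\cdot H^{n-1}=\deg Q_j$. Define Segre classes by $\sum(-1)^bs_b=1/c$. The kernel of $Q'_j\to Q'_{j+1}$ has rank $\rho_j$, so the Whitney formula gives
\begin{equation}\label{whitney}
c_n(N)=\prod_{j=1}^l\ \sum_{a+b=\rho_j}(-1)^b\,c_a(Q'_j)\,s_b(Q'_{j+1}).
\end{equation}
When expanded, this has $\prod(\rho_j+1)\leq2^n$ terms.

The Schur classes of a globally generated bundle are pullbacks of Schubert classes. By Kleiman's transversality theorem, any product of total degree $n$ of Schur classes of the $Q'_j$ is nonnegative. By the Pieri rule, $c_1^a$ is a sum of Schur classes with positive integer coefficients, and both $c_a$ and $s_a$ occur in it. Hence each term of \eqref{whitney} is bounded in absolute value by an intersection number
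\[
\prod_{j=1}^l A_j^{a_j}A_{j+1}^{b_j},\qquad a_j+b_j=\rho_j.
\]

If $A$ is nef, Siu's inequality \cite[Theorem 2.2.15]{Lazarsfeld} shows that $tH-A$ is big for every rational $t>n\,(A\cdot H^{n-1})/d$. It follows that $(n^2\sigma_j/d)H-A_j$ and $(n^2\sigma_j/d)H-A_{j+1}$ are pseudoeffective. A pseudoeffective class has nonnegative intersection with any $n-1$ nef classes, so we may replace the factors above by multiples of $H$, one at a time. We obtain
\begin{equation}\label{onX}
c_n(N)\leq 2^n\,d\prod_{j=1}^l\Bigl(\frac{n^2\sigma_j}{d}\Bigr)^{\rho_j}=(2n^2)^n\,d^{1-n}\prod_{j=1}^l\sigma_j^{\rho_j}.
\end{equation}

It remains to compare the $\sigma_j$ with the slopes on $C$. Each $G_j$ is locally free along $C$, and $G_j|_C$ has slope $\sigma_j$. Theorem \ref{GM} gives $\mu_{\min}(G_j|_C)\geq\sigma_j-(n-1)d$, and by (S2) the same bound holds for $\mu_{\min}(N_j|_C)$. All slopes of $N|_C$ are at least $d$. So for $\rk N_{j-1}<i\leq\rk N_j$, property (S3) yields
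\[
\sigma_j\leq\mu_i(N|_C)+(n-1)d\leq n\,\mu_i(N|_C).
\]
Substituting this in \eqref{onX} proves the proposition.
\end{proof}

For use in section \ref{application} we allow finitely many double points. We call $\pi\colon X\to\PP^{2n}$ a \emph{near embedding} of the smooth projective $n$-fold $X$ if $\pi$ is unramified, $\pi$ is injective outside a finite set, and $H=\pi^*\OO(1)$ is very ample. Its degree is $d=H^n$, and its normal bundle is $N=\pi^*T_{\PP^{2n}}/T_X$.

\begin{proposition}\label{section}
Let $\pi\colon X\to\PP^{2n}$ be a near embedding with $n\geq2$, and let $C$ be the intersection of $n-1$ general members of $|H|$. Then $\pi$ embeds $C$ as a curve of degree $d$ in $\PP^{2n}$, and
\[
B(C)\,c_n(N)\leq(2^nn^3)^n\,d^2.
\]
\end{proposition}

\begin{proof}
The curve $C$ avoids any given finite set, so $\pi|_C$ is an embedding. Its normal bundle $N_C$ in $\PP^{2n}$ has rank $2n-1$ and fits in an exact sequence
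\[
0\to\OO_C(H)^{\oplus(n-1)}\to N_C\to N|_C\to0.
\]
Applying Lemma \ref{half} $n-1$ times gives $\mu_i(N_C)\geq2^{1-n}\mu_i(N|_C)$ for $i\leq n$. The remaining $n-1$ slopes of $N_C$ are at least $d$. By the Euler sequence $N(-H)$ is globally generated, so Proposition \ref{chern} gives
\[
\prod_{i=1}^{2n-1}\mu_i(N_C)\geq 2^{-n(n-1)}\,d^{n-1}\prod_{i=1}^n\mu_i(N|_C)\geq(2^nn^3)^{-n}\,d^{2n-2}\,c_n(N).
\]
The left side equals $d^{2n}/B(C)$.
\end{proof}

We turn to the second part. Fix a curve $C\subset\PP^{m+1}$ of degree $d$, with $m\geq 1$, and abbreviate $\mu_i=\mu_i(N_C)$ and $B=B(C)$. The slopes may have very different sizes, so we separate the large ones from the small ones.

\begin{definition}
A real number $\lambda>0$ is a \emph{gap} for $C$ if no $\mu_i$ lies in $(\lambda,3\lambda]$. Given a gap, we put $G=N_C^{>3\lambda}$ and let $E\subset T_{\PP^{m+1}}|_C$ be the preimage of $G$, so that there is an exact sequence
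\[
0\to T_C\to E\to G\to0.
\]
The \emph{height} of a rational section of $E^\vee$ is the degree of its polar divisor.
\end{definition}

Thus $E$ consists of the tangent direction together with the very positive normal directions. We allow $G=0$. A rational section of $E^\vee$ which vanishes on $T_C$ and has polar divisor $P$ is a map $G\to\OO_C(P)$. By (S1) we conclude:
\begin{equation}\label{unique}
\text{a rational section of $E^\vee$ of height at most $3\lambda$ which vanishes on $T_C$ is zero.}
\end{equation}

So the differential of a rational function has at most one extension to $E$ of small height. The key point is that such an extension exists whenever the function has small degree.

\begin{lemma}\label{extend}
Let $\lambda$ be a gap for $C$, and let $u\in\CC(C)$ satisfy $2^{2m+1}B\deg u\leq\lambda$. Then there is a rational section $\varphi_u$ of $E^\vee$ of height at most $\lambda$ whose restriction to $T_C$ is $du$.
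\end{lemma}

\begin{proof}
Put $\delta=\deg u$ and $k=\rk G$. If $u$ is constant we take $\varphi_u=0$. If $k=0$ we take $\varphi_u=du$, which has height at most $2\delta\leq\lambda$. So assume that $\delta>0$ and $k>0$.

Embed $C$ in $Z=\PP^{m+1}\times\PP^1$ as the graph of $u$, and put $T=u^*T_{\PP^1}$. The normal bundle of the graph is $\widetilde N=(T_{\PP^{m+1}}|_C\oplus T)/T_C$, and there is an exact sequence
\[
0\to T\to\widetilde N\to N_C\to0.
\]
The slopes of $\widetilde N$ are positive by (S2). The ample class $L=\OO(\delta,d)$ on $Z$ has $L^{m+2}=(m+2)\delta^{m+1}d$ and $L\cdot C=2d\delta$. Lemma \ref{volume} therefore gives
\begin{equation}\label{upper}
\prod_{i=1}^{m+1}\mu_i(\widetilde N)\leq 2^{m+1}d^{m+1}\delta.
\end{equation}

Let $\widetilde G=(E\oplus T)/T_C$ be the preimage of $G$ in $\widetilde N$, and put $\nu=\mu_{\min}(\widetilde G)$. We claim that $\nu\leq\lambda$. Suppose instead that $\nu>\lambda$. We bound each slope of $\widetilde N$ from below.
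\begin{enumerate}
\item For $i\leq k$ we have $\mu_i(\widetilde N)\geq\mu_i/2$, by Lemma \ref{half}.
\item We have $\mu_{k+1}(\widetilde N)\geq\nu$, by (S3) applied to $\widetilde G$.
\item For $k<i\leq m$ we have $\mu_{i+1}(\widetilde N)\geq\mu_i$. Indeed, the preimage of $N_C^{\geq\mu_i}$ in $\widetilde N$ has rank at least $i+1$, and it is an extension of $N_C^{\geq\mu_i}/G$ by $\widetilde G$. Since $\mu_i\leq\lambda<\nu$, the bound follows from (S2) and (S3).
\end{enumerate}
Multiplying these inequalities, we find
\[
\prod_{i=1}^{m+1}\mu_i(\widetilde N)\geq2^{-m}\,\nu\prod_{i=1}^m\mu_i=\frac{2^{-m}\,\nu\,d^{m+1}}{B}.
\]
Comparison with \eqref{upper} gives $\nu\leq2^{2m+1}B\delta\leq\lambda$. This contradiction proves the claim.

By Lemma \ref{half}, the first $k$ slopes of $\widetilde G$ exceed $3\lambda/2$. Hence the last graded piece of the Harder--Narasimhan filtration of $\widetilde G$ is a line bundle $Q$ of degree $\nu$. The quotient map $\widetilde G\to Q$ is a pair of maps $\alpha\colon E\to Q$ and $\beta\colon T\to Q$ with
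\[
\alpha|_{T_C}+\beta\circ du=0.
\]
If $\beta$ were zero, $Q$ would be a quotient of $G$, contrary to (S1). The vector field $\partial/\partial u$ identifies $T$ with $\OO_C(2u^*(\infty))$. Through $\beta$ this extends to an identification of $Q$ with $\OO_C(P)$ for an effective divisor $P$ of degree $\nu\leq\lambda$. Then $\varphi_u=-\alpha\colon E\to\OO_C(P)$ has the required properties.
\end{proof}

On a Humbert curve there are two functions of small degree whose differentials have a ratio of large degree. They are linked by a chain of relations, each of which involves at most three functions. By \eqref{unique} every relation in the chain is inherited by the extended differentials, however long the chain is.

\begin{proposition}\label{curves}
If a curve $C\subset\PP^{m+1}$ dominates a Humbert curve of type $r$, then
\[
r<4(m+2)\,12^m\,B(C).
\]
\end{proposition}

\begin{proof}
By hypothesis there are nonconstant functions $x,y_1,\dots,y_r$ on $C$ with $y_j^2=x-a_j$, where the $a_j$ are distinct. The $y_j$ have a common polar divisor, whose degree we call $\theta$. Then $x$ has degree $2\theta$, and each partial sum $z_j=y_1+\dots+y_j$ has degree at most $\theta$.

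Put $\lambda_0=4^{m+1}B\theta$. One of the $m+1$ disjoint intervals $(3^j\lambda_0,3^{j+1}\lambda_0]$, $0\leq j\leq m$, contains none of the $m$ slopes of $N_C$. So there is a gap $\lambda$ with
\[
\lambda_0\leq\lambda\leq3^m\lambda_0.
\]
Lemma \ref{extend} provides sections $\varphi_x$, $\varphi_{y_j}$, $\varphi_{z_j}$ of height at most $\lambda$, with $\varphi_{z_1}=\varphi_{y_1}$. The rational sections
\[
\varphi_x-2y_j\varphi_{y_j}\qquad\text{and}\qquad\varphi_{z_j}-\varphi_{z_{j-1}}-\varphi_{y_j}\quad(j\geq2)
\]
vanish on $T_C$. Their heights are at most $2\lambda+\theta\leq3\lambda$ and $3\lambda$ respectively, so they are zero by \eqref{unique}. Consequently
\[
\varphi_{z_r}=w\,\varphi_x,\qquad\text{where}\qquad w=\sum_{j=1}^r\frac1{2y_j}.
\]
The zero divisors of the $y_j$ have pairwise disjoint supports, so the polar divisor of $w$ has degree exactly $r\theta$.

Since $dx\neq0$, the section $\varphi_x$ spans a line subbundle $\Lambda\subset E^\vee$. The section $w\varphi_x$ has at most $\lambda$ poles, so $\varphi_x$ has at least $r\theta-\lambda$ zeros as a rational section of $\Lambda$. It has at most $\lambda$ poles, and therefore
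\[
\deg\Lambda\geq r\theta-2\lambda.
\]

On the other hand, the preimage of $\Lambda$ under the surjection $\Omega_{\PP^{m+1}}|_C\to E^\vee$ is an extension of $\Lambda$ by $(N_C/G)^\vee$. It has negative degree, because $\Omega_{\PP^{m+1}}|_C$ is a subbundle of $\OO_C(-1)^{\oplus(m+2)}$. All slopes of $N_C/G$ are at most $\lambda$, so
\[
\deg\Lambda<\deg(N_C/G)\leq m\lambda.
\]
Together the two bounds give $r\theta<(m+2)\lambda\leq(m+2)\,3^m\,4^{m+1}B\theta$.
\end{proof}

We combine the two parts. Put
\[
R_n=4(2n+1)\,12^{2n-1}\,(2^nn^3)^n.
\]

\begin{theorem}\label{inequality}
Let $\pi\colon X\to\PP^{2n}$ be a near embedding of a smooth projective variety of dimension $n\geq2$, with degree $d$ and normal bundle $N$. If $X$ or $\overline X$ has a nonconstant morphism to a Humbert curve of type $r$, then
\[
r\,c_n(N)<R_n\,d^2.
\]
\end{theorem}

\begin{proof}
The conjugate of $\pi$ is a near embedding of $\overline X$ with the same values of $d$ and $c_n(N)$, so we may assume that the morphism is defined on $X$. We may also assume that $c_n(N)>0$. Let $C$ be the curve of Proposition \ref{section}. It has positive intersection with a fiber of the morphism, so it dominates the Humbert curve. Proposition \ref{curves} with $m=2n-1$, followed by Proposition \ref{section}, gives
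\[
r\,c_n(N)<4(2n+1)\,12^{2n-1}\,B(C)\,c_n(N)\leq R_n\,d^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r=R_n$, and let $Y$ be the ball quotient $Y_r$ of Proposition \ref{groups}, or any finite \'etale cover of it. Suppose that $X\subset\PP^{2n}$ is smooth of dimension $n$ and degree $d$, and that $\pi_1(Y)$ is a retract of $\pi_1(X)$. Then $X$ or $\overline X$ has a nonconstant morphism to a Humbert curve of type $r$. The self-intersection formula \cite[Corollary 6.3]{Fulton} gives $c_n(N)=d^2$. By Theorem \ref{inequality} we get $r<R_n$, a contradiction.
\end{proof}

\section{Application to Double Points of Projections}\label{application}

Let $X\subset\PP^M$ be a smooth projective variety of dimension $n\geq2$ and degree $d$, with $M\geq2n$. A general linear projection $\pi\colon X\to\PP^{2n}$ is a near embedding. Let $\delta(X)$ be the number of unordered pairs of distinct points which it identifies, counted with multiplicity. The double point formula \cite[Theorem 9.3]{Fulton} reads
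\[
2\delta(X)=d^2-c_n(N).
\]
Since $N$ is globally generated, $c_n(N)\geq0$, and so $0\leq\delta(X)\leq d^2/2$. Theorem \ref{main} says that a condition on the fundamental group can rule out the value $0$. By passing to smaller subgroups of Hirzebruch's lattice we can force $\delta(X)$ to lie near the other end of this range, uniformly in the variety and in the embedding.

\begin{theorem}\label{double}
For every $n\geq2$ and $\varepsilon>0$ there is a ball quotient $Y$ with the following property. If $X\subset\PP^M$ is a smooth projective variety of dimension $n$ and degree $d$, and $\pi_1(Y)$ is a retract of $\pi_1(X)$, then $M\geq 2n+1$ and
\[
\delta(X)>(1-\varepsilon)\frac{d^2}{2}.
\]
\end{theorem}

\begin{proof}
We may assume that $\varepsilon\leq1$. Take $Y=Y_r$ with $r\geq R_n/\varepsilon$. The proof of Theorem \ref{main} shows that $M\geq2n+1$. Proposition \ref{groups} and Theorem \ref{inequality}, applied to a general projection, give $c_n(N)<\varepsilon d^2$. The estimate now follows from the double point formula.
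\end{proof}

\begin{example}
For surfaces the constant is $R_2=35\,389\,440$, which we have not tried to optimize. Let $r=100R_2$. For every smooth projective surface with fundamental group $\pi_1(Y_r)$ and every embedding of it of degree $d$, a general projection to $\PP^4$ has more than $0.495\,d^2$ double points.
\end{example}

\end{document}
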